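# Scattering directions determine travel times: no smooth invisible lens in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact non-trapping Riemannian manifold of dimension $n\ge3$ with strictly convex boundary. We prove that every compact Riemannian manifold with the same scattering data as $M$ also has the same lens data. Nothing is assumed about the convexity, topology, trapped set or conjugate points of the second manifold. In particular, Euclidean balls are scattering rigid. This answers a question of Wen, who settled the two-dimensional case.

## 1. Introduction

All Riemannian manifolds with boundary below are compact, connected and smooth up to the boundary.

Let $Q$ be such a manifold, with boundary $B$ and interior $Q^\circ$, and put
$$D=\{(x,p)\in T^*B:\ |p|<1\}.$$
Each $\xi\in D$ is the tangential part of a unique inward unit vector. Follow the geodesic of this vector until it first returns to $B$, and call this segment the *chord* of $\xi$. Let $\tau_Q(\xi)$ be its length. Let $S_Q(\xi)\in T^*B$ be its endpoint together with the tangential part of its final velocity.

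The boundary metric and $S_Q$ form the *scattering data*. Adding the travel times $\tau_Q$ gives the *lens data*. A manifold is *scattering rigid* (or *lens rigid*) if these data determine it up to an isometry fixing the boundary. It is *non-trapping* if every geodesic leaves it in finite time.

**The problem.** Do the scattering data determine the travel times? In general they do not. The round $S^n$ and $\mathbb{RP}^n$, each with a small ball removed, have the same scattering data, but their travel times differ by $\pi$.

Even for a Euclidean ball there is a near counterexample, the *invisible Eaton lens*. This is a metric on the ball with one singular point. Every ray missing that point makes a full loop and then leaves exactly as it would in vacuum. The boundary of this lens is totally geodesic, so strict convexity cannot be recovered locally from scattering data.

Wen [W, §1] asked whether there is an invisible lens without singularities or, in his equivalent formulation, whether flat balls are scattering rigid.

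**Previous results.**

- If both manifolds are assumed to be non-trapping with strictly convex boundary, the first variation formula gives equality of travel times. This argument goes back to Michel [Mic].
- Croke [C2] proved scattering rigidity of the flat product of a circle and a ball of dimension at least two.
- Wen [W] proved that simple surfaces are scattering rigid. Here *simple* means non-trapping, with strictly convex boundary and no conjugate points. His proof uses knots in the projectivized tangent bundle, and he notes that it works only in dimension two.
- Croke and Wen [CW] showed that scattering data determine lens data for a larger class of surfaces.

To my knowledge, the question was open in every dimension $n\ge3$, even for the Euclidean ball.

**Theorem.** *Let $M$ be non-trapping, with strictly convex boundary $B$ and dimension $n\ge3$. Let $N$ be any Riemannian manifold whose boundary is isometrically identified with $B$. Suppose that every chord of $N$ is finite and that $S_N=S_M$ on $D$. Then:*

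1. *$\tau_N=\tau_M$.*
2. *$N$ is non-trapping, and $B$ has the same second fundamental form in $N$ as in $M$.*
3. *A chord of $M$ has non-conjugate endpoints if and only if the corresponding chord of $N$ does. In that case the two chords have the same Morse index.*

The manifold $M$ may have conjugate points. The theorem reduces scattering rigidity of $M$ to lens rigidity, which is not addressed here. Known lens rigidity results then give the following.

**Corollary.** *Let $n\ge3$.*

*(a) A non-trapping manifold with strictly convex boundary is scattering rigid if and only if it is lens rigid.*

*(b) Euclidean balls are scattering rigid. Thus there is no smooth invisible lens, whatever its topology or anisotropy.*

*(c) Let $(M,g)$ be as in the Theorem and satisfy the convex foliation hypothesis of [SUV, Theorem 1.3]. Then every metric on $M$ with the same scattering data is isometric to $g$ by a diffeomorphism fixing the boundary.*

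*Proof.* Part (a) follows from (1). In (b), conclusions (1)–(3) show that $N$ is simple and has the boundary distance function of the ball. Such a manifold is isometric to the ball by Gromov's theorem [Gr]; see also [C1]. For (c), Stefanov, Uhlmann and Vasy prove the conclusion when the second metric has strictly convex boundary and the same lens data. These hypotheses are (1) and (2). ∎

**Method.** The starting point is an idea of Herreros [H]. Scattering data detect conjugate points on the boundary, so information about the index form can be carried between short chords and long ones. She uses this to transfer simplicity between two magnetic systems that agree outside a domain. In her setting both boundaries are convex, and the travel time problem does not arise.

Here $N$ may have no short chords, so we run her idea in the opposite direction. We first show by a global argument that the scattering data determine the Morse index itself. We then apply this to the short chords of $M$. If their counterparts in $N$ were long, they would have to contain conjugate points.

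The global argument uses the difference of two generating functions. This device is familiar from Viterbo [V], and a sheaf-theoretic counterpart appears in Guillermou [Gu]. We prove the version we need.

## 2. First consequences of the scattering data

Assume the hypotheses of the Theorem. Extend $M$ and $N$ to closed Riemannian manifolds, so that their geodesic flows are complete.

We use the following standard facts about $M$. The map $S:=S_M$ is a diffeomorphism of $D$. The function $\tau_M$ is smooth on $D$ and extends continuously by zero to $|p|=1$.

Since $S_N=S$, the chords of $N$ also exit transversally. Hence $\tau_N$ is smooth on $D$.

**Lemma 1 (Herreros).** *Write $S(x,p)=(y,p')$. In either manifold, the endpoints of the chord of $(x,p)$ are conjugate if and only if $\partial y/\partial p$ is singular.*

*Proof.* Varying $p$ produces exactly the normal Jacobi fields $J$ along the chord $\gamma$ with $J(0)=0$. The exit point varies by
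$$\delta y=J(\tau)+\delta\tau\,\dot\gamma(\tau).$$
Since $J\perp\dot\gamma$ and $\dot\gamma(\tau)$ is transverse to $B$, we have $\delta y=0$ if and only if $J(\tau)=0$. ∎

**Lemma 2.** *Let $Q$ have dimension $n\ge3$. Suppose that all its chords are finite and exit transversally, and that every unit vector over $Q^\circ$ is tangent to a chord. Then $Q$ is contractible and $\partial Q$ is homotopy equivalent to $S^{n-1}$.*

*Proof.* The geodesic flow identifies the unit tangent bundle $UQ^\circ$ with $D\times(0,1)$. Hence $UQ^\circ\simeq\partial Q$.

Let $\widetilde Q$ be the universal cover of $Q^\circ$. Then $U\widetilde Q$ is homotopy equivalent to a connected cover $\widetilde B$ of $\partial Q$ of degree $|\pi_1Q|$. For $j\ge0$, the integral Gysin sequence contains
$$H_{j+n}(\widetilde Q)\to H_j(\widetilde Q)\to H_{j+n-1}(\widetilde B).$$
The first group vanishes because $\widetilde Q$ is a noncompact $n$-manifold.

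For $j>0$ the last group also vanishes, so $\widetilde Q$ is contractible. For $j=0$ we get $H_{n-1}(\widetilde B)\ne0$, so $\widetilde B$ is compact and $\pi_1Q$ is finite. Now $1=\chi(\widetilde Q)=|\pi_1Q|\,\chi(Q)$, so $\pi_1Q$ is trivial. Thus $Q$ is contractible and $\partial Q\simeq UQ^\circ\simeq S^{n-1}$. ∎

Lemma 2 applies to $M$. In particular, $B$ is connected and simply connected.

**Lemma 3.** *There is a constant $L\ge0$ with $\tau_N=\tau_M+L$.*

- *If $L=0$, the second fundamental forms of $B$ in $M$ and $N$ agree.*
- *If $L>0$, then $B$ is totally geodesic in $N$, and every unit speed geodesic of $B$ is $L$-periodic.*

*In both cases every unit vector over $N^\circ$ is tangent to a chord, and $N$ is contractible.*

*Proof.* Let $\lambda$ be the canonical one-form on $T^*B$. The first variation formula gives
$$d\tau_N=S^*\lambda-\lambda=d\tau_M.$$
As $D$ is connected, $\tau_N-\tau_M$ is a constant $L$. Letting $|p|\to1$ gives $L\ge0$.

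In either manifold $Q$, let $\rho$ be the signed distance to $B$, positive inside. Let $\varphi_t$ be the geodesic flow and $X$ its generator. For unit vectors $w$ near $B$, put $\mu(w)=d\rho(w)$. For a unit vector $v$ tangent to $B$, put
$$h_Q(v)=\operatorname{Hess}\rho(v,v)=d\mu(X(v)).$$
Strict convexity says that $h_M(v)<0$. Finally, let
$$v_\theta=\cos\theta\,v+\sin\theta\,\nabla\rho,\qquad V=\frac{d}{d\theta}\Big|_{\theta=0}v_\theta ,$$
so that $d\mu(V)=1$.

In $M$, along the geodesic $\gamma_\theta$ of $v_\theta$, we have
$$\rho(\gamma_\theta(t))/t=\theta+\tfrac12h_M(v)\,t+O(\theta^2+t^2).$$
By the implicit function theorem, the exit time for small $\theta>0$ is
$$t(\theta)=c\theta+O(\theta^2),\qquad c=-2/h_M(v).$$
The exit vector therefore has $\mu=-\theta+O(\theta^2)$.

In $N$ the exit vector is $\varphi_{L+t(\theta)}(v_\theta)$. It has the same base point and the same tangential and normal components as the exit vector in $M$. Letting $\theta\to0$ gives
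$$\varphi_L(v)=v\quad\text{for all }v\in UB.\tag{1}$$
Differentiating the normal component at $\theta=0$ gives
$$d\mu(d\varphi_LV)+c\,h_N(v)=-1.\tag{2}$$
If $d\varphi_LV=V$, then (2) says that $h_N(v)=h_M(v)$. This settles the case $L=0$.

Suppose $L>0$. The geodesic of $v$ on $[0,L]$ is a limit of chords, so it stays in $N$. Hence $h_N(v)\ge0$. By the Gauss formula,
$$X(v)=X_B(v)+h_N(v)V,$$
where $X_B$ generates the geodesic flow of $B$. By (1), $d\varphi_L$ fixes $X(v)$ and every vector tangent to $UB$, including $X_B(v)$. If $h_N(v)\ne0$, it therefore fixes $V$. Then $h_N(v)=h_M(v)<0$, a contradiction. So $h_N\equiv0$, and (1) gives the periodicity.

For the last assertion, the set of vectors in $UN^\circ$ tangent to chords is nonempty, and it is open by transversality. To see that it is closed, suppose that $\varphi_{t_j}(w_j)\to w\in UN^\circ$, where $w_j$ is inward and $0<t_j<\tau_N(w_j)$. Since $\tau_N$ is bounded, we may assume $w_j\to w_\infty$ and $t_j\to t_\infty$.

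If $w_\infty$ were tangent to $B$, then $w$ would lie over $B$. For $L=0$ this is because $t_\infty=0$, and for $L>0$ it is because $B$ is totally geodesic. Hence $w_\infty$ is strictly inward, and $w$ is tangent to its chord. Since $UN^\circ$ is connected, every vector in it is tangent to a chord, and Lemma 2 applies. ∎

## 3. Comparing two Morse families

From now on homology has coefficients in $\mathbb Z/2$.

A *Morse family* over $B$ consists of a compact manifold $W$, a submersion $\pi:W\to B$, and a smooth function $F:W\to[a,b]$ with these properties:

- $\partial W$ is the union of $\partial_-W=F^{-1}(a)$ and $\partial_+W=F^{-1}(b)$.
- The derivative $d_vF$ along the fibres is nonzero on $\partial W$ and is transverse to the zero section.

By Ehresmann's theorem, $(W,\partial_\pm W)\to B$ is a fibre bundle. We write $W_y$ for the fibre over $y$.

At a point $q$ of $C=\{d_vF=0\}$, the differential $dF$ is the pullback of a covector $\iota(q)\in T^*_{\pi(q)}B$. The family *generates* an embedded submanifold $\Lambda\subset T^*B$ if $\iota:C\to\Lambda$ is a diffeomorphism. It has *degree $d$* if $H_*(W_y,\partial_-W_y)$ is $\mathbb Z/2$ in degree $d$ and zero otherwise.

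**Lemma 4.** *Let two Morse families $(W_1,F_1)$ and $(W_2,F_2)$ have the same degree $d$ and generate the same connected embedded submanifold $\Lambda$. Let $q_j\in C_j$ satisfy $\iota_1(q_1)=\iota_2(q_2)$, and suppose that both are nondegenerate as critical points on their fibres. Then their Morse indices $i_1,i_2$ on the fibres are equal.*

*Proof.* Let $m$ be the fibre dimension of $W_2$. Consider
$$G=F_1-F_2\quad\text{on}\quad Z=W_1\times_BW_2 .$$
The critical points of $G$ are the pairs in $C_1\times C_2$ with the same image in $T^*B$. They form a copy of $\Lambda$ in the interior of $Z$.

A null vector of the Hessian of $G$ satisfies the linearizations of $d_vF_1=0$ and $d_vF_2=0$. By transversality, its two components are tangent to $C_1$ and $C_2$. The remaining linearized equation says that they have the same image in $T\Lambda$. So the kernel of the Hessian is exactly the tangent space of the critical manifold. Thus $G$ is Morse–Bott, and its index $r$ is constant because $\Lambda$ is connected.

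We first compute $r$ at $(q_1,q_2)$. By the Morse lemma with parameters, $F_j$ is locally the sum of a function $\ell_j(y)$ and a nondegenerate quadratic form of index $i_j$ in the fibre variables. Locally $\Lambda$ is the graph of both $d\ell_1$ and $d\ell_2$, so $\ell_1-\ell_2$ is constant. Hence
$$r=i_1+(m-i_2).\tag{3}$$

We now compute $r$ topologically. Near $\partial Z$, the fibrewise vector field $(-\nabla_vF_1,+\nabla_vF_2)$ strictly decreases $G$ and is transverse to every face. Patch it with $-\nabla G$ in the interior by a partition of unity. For the resulting flow, $Z$ is an isolating block with exit set
$$Z^-=(\partial_-W_1\times_BW_2)\cup(W_1\times_B\partial_+W_2).$$
The function $G$ has only one critical value, so the maximal invariant set in $Z$ is the critical manifold.

The homology of a block relative to its exit set is the homology Conley index of that invariant set [Co]. For a Morse–Bott critical manifold, this index is the Thom space of the negative normal bundle. Therefore
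$$H_*(Z,Z^-)\cong H_{*-r}(\Lambda).$$

On the other hand, $(Z,Z^-)$ is a bundle pair over $B$ with fibre
$$(W_{1,y},\partial_-W_{1,y})\times(W_{2,y},\partial_+W_{2,y}).$$
By Poincaré–Lefschetz duality, the second factor has homology $\mathbb Z/2$, concentrated in degree $m-d$. By the Künneth formula, the product has homology $\mathbb Z/2$, concentrated in degree $m$. The Serre spectral sequence then gives
$$H_*(Z,Z^-)\cong H_{*-m}(B).$$
Comparing the lowest nonzero degrees gives $r=m$. By (3), $i_1=i_2$. ∎

## 4. The scattering data determine the Morse index

**Proposition 5.** *Let $\xi_0=(x_0,p_0)\in D$, and suppose that its chord in $M$ has non-conjugate endpoints. Then its chords in $M$ and $N$ have the same Morse index.*

*Proof.* By Lemma 1, the endpoints are also non-conjugate in $N$. For $Q=M$ and $Q=N$ we construct Morse families of degree $n-1$ that generate the same submanifold. The constants $\sigma,a,b,k$ and the function $f$ below are the same for both manifolds.

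**Step 1. Broken geodesics.** By Lemma 3, $B$ is either strictly convex or totally geodesic in $Q$. So there is $r_0>0$ such that any two points of $Q$ at distance less than $r_0$ are joined by a unique short geodesic, which lies in $Q$ and depends smoothly on them. This is standard in the strictly convex case. In the totally geodesic case, a short geodesic leaving $Q$ would contain an exterior arc with both ends on $B$. This is impossible, because the short geodesic between nearby points of $B$ lies in $B$.

Fix $\sigma\in(|p_0|,1)$. Choose $a\in(0,1)$, $b$, and an integer $k\ge2$ such that
$$2a\le\min_{|p|\le\sigma}\tau_M,\qquad b=\sup\tau_N+2,\qquad (b+1)/\sqrt k<r_0 .$$
For $q=(q_0,\dots,q_k)\in B\times Q^{k-1}\times B$, put
$$E(q)=\Big(k\sum_{i=1}^k d(q_{i-1},q_i)^2\Big)^{1/2},\qquad \pi(q)=q_k .$$
Let $P=\{E<b+1\}$. Let $P^\circ\subset P$ be the subset where $q_1,\dots,q_{k-1}\in Q^\circ$. On $P\cap\{E>0\}$, which contains $P^\circ$, the function $E$ is smooth with bounded gradient.

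Let $f\in C^\infty(B)$ satisfy
$$|f|<a/2,\qquad |df|\le\sigma.\tag{4}$$
It will be specified in Step 5. Let $\beta:(0,\infty)\to[0,\infty)$ be smooth, convex and nonincreasing, with $\beta=0$ on $[1,\infty)$ and $\beta(u)\to\infty$ as $u\to0$. Convexity gives $\beta\le|\beta'|$. For $s\in[0,1]$ and small $\varepsilon>0$, define on $P^\circ$
$$F_{s,\varepsilon}(q)=sf(q_0)+E(q)+\sum_{i=1}^{k-1}\beta\big(\rho(q_i)/\varepsilon\big).$$
The last sum is a barrier, which makes $\{F_{s,\varepsilon}\le b\}$ compact in $P^\circ$.

Let $C_s$ be the set of chords of the covectors $s\,df(x)$, $x\in B$, each divided into $k$ equal parts. The union of the $C_s$ is compact in $P^\circ$. So for small $\varepsilon$ the barrier vanishes on a fixed neighbourhood of this union. By the first variation formula, the points of $C_s$ are then critical on the fibres of $\pi$. Their critical values lie in $(a,b)$.

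**Step 2. There are no other critical points.** We claim that for all small $\varepsilon$ and all $s$, every fibre-critical point of $F_{s,\varepsilon}$ with value in $[a,b]$ belongs to $C_s$.

Otherwise, take counterexamples $q^j$ with parameters $\varepsilon_j\to0$ and $s_j\to s$. Since $E(q^j)\le b+1/2$, we may assume that $q^j\to q\in P$. The critical point equations for $0<i<k$ are
$$-\nabla_{q_i}E+\lambda_i^j\nabla\rho=0,\qquad \lambda_i^j=-\varepsilon_j^{-1}\beta'\big(\rho(q_i^j)/\varepsilon_j\big)\ge0.\tag{5}$$
Thus the $\lambda_i^j$ are bounded, and we may assume $\lambda_i^j\to\lambda_i$. Since $\beta\le|\beta'|$, the barrier at $q^j$ is $O(\varepsilon_j)$. Hence $E(q)\ge a/2>0$, and we may pass to the limit in (5).

If $q_i\in Q^\circ$, then $\lambda_i=0$. Suppose that $q_i\in B$. The vector $-\nabla_{q_i}E$ is a positive multiple of
$$\exp_{q_i}^{-1}q_{i-1}+\exp_{q_i}^{-1}q_{i+1}.$$
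Its inward normal component is nonnegative, because both segments lie in $Q$. So (5) again forces $\lambda_i=0$.

Therefore $q$ is a nonconstant unbroken geodesic in $Q$, equally subdivided. The equation in $q_0$ says that its initial unit velocity has tangential part $s\,df(q_0)$. This has norm less than one, so the geodesic starts strictly inward. It stays in $Q$ and ends on $B$, and chords exit transversally. It is therefore exactly one chord, and $q\in C_s$.

For large $j$ the barrier now vanishes near $q^j$. The preceding paragraph applied to $q^j$ gives $q^j\in C_{s_j}$, a contradiction.

**Step 3. The Morse family.** Fix a small $\varepsilon$, and set
$$F=F_{1,\varepsilon},\qquad W=\{a\le F\le b\}.$$
By Step 2, the fibre-critical set is $C_1$, and it avoids $\partial W$.

We check transversality. A solution of the linearization of $d_vF=0$, with $q_k$ allowed to vary, is a Jacobi field $J$ along the chord $\gamma:[0,1]\to Q$. It is tangent to $B$ at both ends and satisfies the linearization of the initial condition $p=df(x)$.

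If $J(0)=0$, that condition fixes the initial direction, so $J(t)$ is a constant multiple of $t\dot\gamma(t)$. Since $\dot\gamma(1)$ is transverse to $B$, we get $J=0$. The solution space therefore has dimension at most $n-1=\dim B$. Hence the linearization of $d_vF$ is surjective.

By the first variation formula, $\iota$ sends the chord starting at $x$ to $S(df(x))$. So $(W,F)$ is a Morse family generating
$$\Lambda=S(\operatorname{graph}df).$$
This submanifold is connected and embedded, because $S$ is a diffeomorphism. It is the same for $M$ and $N$.

**Step 4. The degree is $n-1$.** Fix $y\in B$, and take all sublevel sets in the fibre over $y$. Let $\Omega$ be the space of $H^1$ paths $[0,1]\to Q$ from $B$ to $y$. Let $\Omega^c$ be the subset where $\int|\dot\gamma|^2<c^2$. We first show that
$$H_*(W_y,\partial_-W_y)\cong H_*(\Omega^b,\Omega^a).\tag{6}$$

By excision, the left side is the homology of the pair of sublevel sets of $F$ at $b$ and $a$. By Step 2, these two values remain regular as $s$ decreases to $0$, and then as $\varepsilon$ decreases. The sublevel sets are compact, so the pair changes only by isotopy.

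For $c=a,b$, the sets $\{F_{0,\varepsilon}<c\}$ increase as $\varepsilon\downarrow0$, and the inclusions between them are homotopy equivalences. Their union is the interior of the manifold with corners $\{E<c\}$, so it has the same homotopy type as that manifold. Finally, $\{E<c\}$ is a deformation retract of $\Omega^c$, by the usual replacement of subarcs with short geodesics [Mil, §16]. This replacement stays in $Q$ by Step 1. This proves (6).

The same construction works with $f=0$ and any levels $0<c<c'$, after enlarging $k$ if necessary. Suppose that $[c,c']$ contains no length of a chord starting normally to $B$. Then the argument of Step 2 shows that there are no critical points between these levels. Hence $\Omega^c\to\Omega^{c'}$ is a homology isomorphism.

All chords starting normally have length in $[2a,b-2]$. This has two consequences.

- The inclusion $\Omega^b\to\Omega$ is a homology isomorphism. Since $Q$ is contractible, $\Omega\simeq B\simeq S^{n-1}$.
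- The inclusion $\Omega^c\to\Omega^a$ is a homology isomorphism for $0<c<a$. For small $c$ it is also null-homotopic, by linear contraction to $y$ in a half-space chart. So $\Omega^a$ has the homology of a point.

By (6), the family has degree $n-1$.

**Step 5. The choice of $f$.** Consider the subdivided chord of $\xi_0$. Its endpoints are not conjugate. Hence the Hessian of $E$ in the variables $q_1,\dots,q_{k-1}$ is nondegenerate, and its index is the Morse index of the chord [Mil, §16].

In coordinates $u$ on $B$ centred at $x_0$, put
$$\psi(u)=p_0\cdot u+K|u|^2 .$$
Suppose that $f$ has the same 2-jet as $\psi$ at $x_0$. In the fibre Hessian of $F$, the Schur complement of the block above is $2K\,\mathrm{Id}$ plus a matrix independent of $K$. Fix $K$ so large that this is positive definite for both $M$ and $N$. Then both fibre Hessians are nondegenerate, and their indices are the Morse indices of the two chords.

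It remains to realize this 2-jet subject to (4). Choose $\sigma'\in(|p_0|,\sigma)$. Choose a cutoff $0\le\zeta\le1$ that equals $1$ near $x_0$ and is supported where $|d\psi|\le\sigma'$. For small $\eta>0$, the function
$$f=\eta\,\zeta\sin(\psi/\eta)$$
has the required 2-jet and satisfies (4).

Lemma 4 now shows that the two indices are equal. ∎

## 5. Proof of the Theorem

Conclusion (3) of the Theorem follows from Lemma 1 and Proposition 5. By Lemma 3, conclusions (1) and (2) follow once we show that $L=0$.

Suppose that $L>0$. Then $B$ is totally geodesic in $N$, and all its unit speed geodesics are $L$-periodic. Fix $x\in B$.

We claim that no unit speed geodesic of $B$ starting at $x$ has a point conjugate to $x$ at a time in $(0,L)$. Suppose that the geodesic with initial vector $v$ has one. Since $B$ is totally geodesic, it is also a conjugate point in $N$. The index form on $[0,L]$ then has a negative direction. By continuity, the same is true for the geodesic of $v_\theta$ when $\theta>0$ is small.

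The chord of $v_\theta$ in $N$ is longer than $L$, so it has positive Morse index. The corresponding chord in $M$ has length $O(\theta)$, so it has non-conjugate endpoints and index zero. This contradicts Proposition 5 and proves the claim.

Thus the exponential map of $B$ at $x$ is a local diffeomorphism on the open ball of radius $L$. Glue two copies of this ball by
$$tv\sim(t-L)v,\qquad |v|=1,\quad 0<t<L .$$
The result is a sphere $S^{n-1}$. By periodicity, the two exponential maps agree on the overlap. They define a local diffeomorphism $S^{n-1}\to B$, which is a covering by compactness.

Both centres map to $x$, so this connected covering has at least two sheets. But $B$ is simply connected by Lemma 2, since $n\ge3$. This contradiction shows that $L=0$. ∎
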